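\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\grh}{\mathfrak h}
\newcommand{\grl}{\mathfrak l}
\newcommand{\grm}{\mathfrak m}
\newcommand{\gra}{\mathfrak a}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

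\title[Orbit numbers of affine Deligne--Lusztig varieties]
{On orbit numbers of affine Deligne--Lusztig varieties
and supersingular abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a non-archimedean local
field. We give an exact formula for the number of Frobenius-stable
$J_b$-orbits on the affine Deligne--Lusztig variety $X_\mu(b)$, for
all $\mu$ and $b$ and all powers of Frobenius. Equivalently, we count
the crystals with $G$-structure that have prescribed Hodge type,
isogeny class and field of moduli. The dimension formula and the
Chen--Zhu formula are the exponent and the coefficient of the leading
term. The method is to show that all Frobenius-stable crystals in an
isogeny class occupy the same Haar volume. As an application we extend
Deuring's count of supersingular elliptic curves to every dimension:
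for $g\ge2$, the number of $g$-dimensional supersingular abelian
varieties with field of moduli in $\F_q$ is a $q$-Catalan number. We
also count the central leaves in every Newton stratum of the Siegel
moduli space.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field $\F_q$ of characteristic $p$. Let $h$ and $t$ be
the class number and the type number of the quaternion $\Q$-algebra
$D_{p,\infty}$ ramified at $p$ and $\infty$. By Deuring's
correspondence, the number of supersingular $j$-invariants in $\F_q$
equals $h$ if $\F_q\supseteq\F_{p^2}$, and $2t-h$ otherwise. Xue and Yu
\cite{XY}, continuing their work with T.-C.~Yang, obtained analogues
of the formulas for $h$ and $t$ for superspecial abelian surfaces with
Weil number $\pm\sqrt q$. From dimension two onwards, however,
superspecial varieties are only a small part of the supersingular ones,
which move in families \cite{LO}. We count the members of these
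families. An object $X$ over $\Fpbar$ is said to have \emph{field of
moduli in $\F_q$} if it is isomorphic to its Frobenius twist $X^{(q)}$.

\begin{thm}\label{thm:ss}
(1) For $g\ge2$, the number of isomorphism classes of $g$-dimensional
supersingular abelian varieties over $\Fpbar$ with field of moduli in
$\F_q$ is
\[
C_g(q)=\sum_{\substack{0\le a_1\le\dots\le a_g\\ a_i<i}}
q^{a_1+\dots+a_g}.
\]

(2) For $g\ge1$, the number of isomorphism classes of principally
quasi-polarized supersingular Dieudonn\'e modules of rank $2g$ over
$\Fpbar$ with field of moduli in $\F_q$ is
\[
S_g(q)=\sum_{m\ge0}\ \sum_{\substack{k_1>\dots>k_m>0\\ k_j\le g+1-2j}}
q^{k_1+\dots+k_m}.
\]
\end{thm}

The classes in (2) index Oort's central leaves \cite{Oort} in the
supersingular locus of the Siegel moduli space. The value $C_g(1)$ is
the $g$-th Catalan number, and the first cases are
\[
\begin{array}{c|l|l}
g&C_g(q)&S_g(q)\\ \hline
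2&1+q&1+q\\
3&1+q+2q^2+q^3&1+q+q^2\\
4&1+q+2q^2+3q^3+3q^4+3q^5+q^6&1+q+q^2+2q^3+q^4.
\end{array}
\]
Each class is counted once, with no weight for its automorphisms.
Nevertheless, unlike $h$ and $t$, the formulas contain no correction
terms depending on $p$.

Theorem~\ref{thm:ss} comes from a formula for arbitrary quasi-split
groups. Let $F$ be a non-archimedean local field of any characteristic,
$L$ the completion of its maximal unramified extension, and $\sigma$
the Frobenius of $L/F$. Fix $n\ge1$, put $\tau=\sigma^n$ and
$F_n=L^\tau$, and let $\F_q$ be the residue field of $F_n$. Let $G$ be
a quasi-split connected reductive $F$-group with Borel subgroup
$B=TU$, and let $\rho$ be the half sum of the positive absolute roots.
Let $K\subset G(L)$ be the parahoric subgroup attached to a
$\sigma$-stable special vertex of the apartment of $T$ over $L$. Such a
vertex always exists, and $K$ is hyperspecial if $G$ is unramified. The
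group $\Lambda=T(L)/(T(L)\cap K)$ is the group of inertia coinvariants
of $X_*(T)$. We write $t^\lambda\in T(L)$ for a representative of
$\lambda\in\Lambda$, chosen in $T(F_n)$ if $\lambda\in\Lambda^\tau$.

For a dominant $\mu\in\Lambda^\tau$ and $b\in G(L)$, the group
$J_b=\{g\in G(L)\mid g^{-1}b\sigma(g)=b\}$ acts on the \emph{affine
Deligne--Lusztig variety}
\[
X_\mu(b)=\{gK\in G(L)/K\mid g^{-1}b\sigma(g)\in Kt^\mu K\}.
\]
Let $[b]$ be the $\sigma$-conjugacy class of $b$. The map
$g\mapsto g^{-1}b\sigma(g)$ identifies $J_b\backslash X_\mu(b)$ with the
set of orbits of $K$ acting on $Kt^\mu K\cap[b]$ by
$\sigma$-conjugation. These are the isomorphism classes of crystals
with $G$-structure of Hodge type $\mu$ in the isogeny class $[b]$. They
are permuted by $\tau$, and we define the \emph{orbit number}
\[
r_q(\mu,b):=\bigl|(J_b\backslash X_\mu(b))^\tau\bigr|.
\]

Each $\lambda\in\Lambda$ determines a $\sigma$-conjugacy class
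$\beta(\lambda)$, whose Newton point is the dominant vector nearest to
the Galois average of $\lambda$; see \eqref{eq:beta}. For $\GL_d$ it is
given by the least concave polygon above the path with successive
slopes $\lambda_1,\dots,\lambda_d$. For $\lambda\in\Lambda^\tau$ put
\[
c_q(\mu,\lambda):=\bigl|(t^\lambda U(F_n)K^\tau\cap Kt^\mu K)/K^\tau\bigr|.
\]
This is the number of $\F_q$-points in the intersection of a
semi-infinite orbit with a Schubert cell. It is a coefficient of a
Satake transform, and hence explicitly known. Our main result is the
following.

\begin{thm}\label{thm:main}
Let $\nu_b$ be the dominant Newton point of $b$. Then
\[
r_q(\mu,b)=q^{-\pair{2\rho,\nu_b}}
\sum_{\lambda\in\Lambda^\tau,\ \beta(\lambda)=[b]}c_q(\mu,\lambda).
\]
\end{thm}

If $G$ splits over $F_n$, the right side is a polynomial in $q$ made of
Hall--Littlewood coefficients (Corollary~\ref{cor:HL}), and
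\begin{equation}\label{eq:lead}
r_q(\mu,b)=\dim V_\mu(\lambda_b)\,
q^{\pair{\rho,\,\mu+\lambda_b-2\nu_b}}+\text{terms of lower degree}.
\end{equation}
Here $V_\mu$ is the representation of the dual group with highest
weight $\mu$, and $\lambda_b$ is the best integral approximation of
$\nu_b$ \cite{HV}. Both quantities in this leading term have been
studied extensively. The exponent is $\dim X_\mu(b)$, by the formula
conjectured by Rapoport and proved in \cite{GHKR,V06,Ham,Zhu}. The
coefficient is the number of $J_b$-orbits of top-dimensional
components, by the conjecture of Chen and Zhu proved by Zhou--Zhu
\cite{ZZ} and Nie \cite{Nie}. Theorem~\ref{thm:main} determines all the
remaining terms. Its proof uses neither of these results and has no
case distinctions.

Several earlier works are close to ours. Viehmann \cite{V08} computed
the cohomology of the moduli spaces of simple $p$-divisible groups.
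Zhou and Zhu \cite{ZZ} count points of $X_\mu(b)$ asymptotically by
twisted orbital integrals. These are weighted by volumes of
stabilizers, so they are the analogue of a mass, whereas $r_q(\mu,b)$
is the analogue of a class number. He, Nie and Yu \cite{HNY} express
point counts of Newton strata in Iwahori double cosets by class
polynomials, which are defined by an algorithm. Our induction over Levi
subgroups follows the reduction in \cite{GHKR} and the
Harder--Narasimhan recursion that Kottwitz and Rapoport used for period
domains (see \cite{DOR}). For minuscule $\mu$ and basic $b$, sums like
ours occur there, and as sums over Dyck paths in Kret's computation of
compact traces \cite{Kret}. What turns such sums into numbers of
isomorphism classes is Proposition~\ref{prop:vol}: every $\tau$-stable
orbit in $[b]$ meets $G(F_n)$ in a set of volume exactly
$q^{\pair{2\rho,\nu_b}}$, whatever its stabilizer is. This sharpens the
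known fact that central leaves have dimension $\pair{2\rho,\nu_b}$ (see
\cite{VW} for loop groups). We prove it for all smooth connected
groups, so that it also applies to parabolic subgroups.

The plan of the paper is as follows. Section~\ref{sec:vol} contains the
volume computation, and Section~\ref{sec:orbit} the proof of the orbit
number formula. We make the formula explicit in Section~\ref{sec:calc},
and prove Theorem~\ref{thm:ss} in Section~\ref{sec:ss}.

\section{Preliminaries on volumes of $\sigma$-conjugacy classes}
\label{sec:vol}

\begin{notn}
Let $\varpi$ be a uniformizer of $F$, and $v$ the valuation of $L$ with
$v(\varpi)=1$. We write $g\cdot x=gx\sigma(g)^{-1}$, and call an orbit
of a group $K$ under this action a \emph{$K$-class}. An isocrystal is a
finite dimensional $L$-vector space $V$ with a $\sigma$-linear
bijection $\varphi$. Slopes are normalized so that $(L,\varpi\sigma)$
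has slope $1$. Let $s_+(\varphi)$ be the sum of the positive slopes and
$-s_-(\varphi)$ the sum of the negative ones, with multiplicities.
Recall that $\dim_FV^\varphi<\infty$, so $\grl^\varphi$ is a finitely
generated $O_F$-module for each $O_L$-lattice $\grl\subset V$.
\end{notn}

In this section $\mathcal H$ is a smooth closed subgroup scheme of
$\GL_d$ over $O_F$ with connected special fiber. Let $H$ be its generic
fiber, $K=\mathcal H(O_L)$, and $K(i)$ the kernel of reduction modulo
$\varpi^i$.

\begin{lem}\label{lem:lang}
Let $A$ be one of $K$, $K(i)$, $K/K(i)$, a $\tau$-stable lattice in
$V_0\otimes_{F_n}L$ for a finite dimensional $F_n$-space $V_0$, or a
quotient of two such lattices.
\begin{enumerate}[(i)]
\item If $A$ and $\tau$ act compatibly on a set, then each
$\tau$-stable $A$-orbit contains a $\tau$-fixed point.
\item If $A^\tau$ is finite and $C\subset A$ is a finite $\tau$-stable
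subgroup, then $|(A/C)^\tau|=|A^\tau|$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lang's theorem and successive approximation, the map
$g\mapsto g^{-1}\tau(g)$ is surjective on $A$. If $\tau(y)=ky$, choose
$g$ with $g^{-1}\tau(g)=k^{-1}$; then $gy$ is fixed. For (ii), the
coset $gC$ is fixed exactly when $g^{-1}\tau(g)\in C$, and there are
$|C|\,|A^\tau|$ such elements $g$.
\end{proof}

In particular, taking $\tau$-invariants commutes with forming quotients
by $A$.

\begin{lem}\label{lem:linear}
Let $V=V_0\otimes_{F_n}L$ be an isocrystal such that $\varphi$ commutes
with $\tau$, and let $\grl$ be a $\tau$-stable lattice. Then the
subgroup $\Omega=(1-\varphi)\grl$ contains a lattice, and for a Haar
measure on $V_0$ we have
\[
\vol(\Omega^\tau)=q^{s_-(\varphi)}\vol(\grl^\tau).
\]
\end{lem}

\begin{proof}
The slope decomposition $V=V_{\ge0}\oplus V_{<0}$ is $\tau$-stable.
Choose $\tau$-stable lattices $\grl_+\subset V_{\ge0}$ and
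$\grl_-\subset V_{<0}$ with $\varphi\grl_+\subset\grl_+$ and
$\varphi^{-1}\grl_-\subset\grl_-$, and scale them so that
$\grl'=\grl_+\oplus\grl_-\subset\grl$. The map $1-\varphi$ is
surjective on $\grl_+/\varpi\grl_+$, being an \'etale endomorphism of a
vector group. Hence it is surjective on $\grl_+$. As $\varphi^{-1}$ is
topologically nilpotent on $\grl_-$, we have
$(1-\varphi)\grl_-=\varphi\grl_-$. Thus
$\Omega'=(1-\varphi)\grl'=\grl_+\oplus\varphi\grl_-$ is a lattice, and
$\Omega'/\grl'$ has length $s_-(\varphi)$. This proves the lemma for
$\grl'$.

The surjection $1-\varphi:\grl/\grl'\to\Omega/\Omega'$ commutes with
$\tau$. Its kernel is the image of $\grl^\varphi$, which is finite. By
Lemma~\ref{lem:lang} we get
$[\grl^\tau:\grl'^\tau]=[\Omega^\tau:\Omega'^\tau]$, and the lemma
follows for $\grl$.
\end{proof}

If $x\in\GL_d(L)$ normalizes $H_L$, then $\Ad(x)\sigma$ makes
$\Lie H\otimes L$ an isocrystal. We denote its invariants by
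$s_\pm(x)$. They depend only on the $H(L)$-class of $x$.

\begin{prop}\label{prop:vol}
Suppose that $x\in\GL_d(L)$ normalizes $H_L$ and that the class
$c=K\cdot x$ is $\tau$-stable. Then $c^\tau\ne\emptyset$. For
$y\in c^\tau$, the set $y^{-1}c^\tau$ is open in $H(F_n)$, and
\[
\vol(y^{-1}c^\tau)=q^{s_+(x)}
\]
for the left Haar measure on $H(F_n)$ with $\vol(K^\tau)=1$.
\end{prop}

When $x\in H(L)$, this says that $\vol(c^\tau)=q^{s_+(x)}$. The more
general statement is needed only in Section~\ref{sec:ss}.

\begin{proof}
The first assertion is Lemma~\ref{lem:lang}(i). Put
$\grm=\Mat_d(O_L)$ and $\grh=\Lie\mathcal H\otimes O_L$, a direct
summand of $\grm$. By smoothness, $k\mapsto k-1$ induces
$\tau$-equivariant isomorphisms
\begin{equation}\label{eq:log}
K(i)/K(j)\simeq\varpi^i\grh/\varpi^j\grh\qquad(1\le i\le j\le2i).
\end{equation}
Let $y\in c^\tau$. Write $\varphi(X)=y\sigma(X)y^{-1}$ for
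$X\in\Mat_d(L)$, so that $k\cdot y=k\varphi(k)^{-1}y$, and put
$\Omega=(1-\varphi)\grh$. By Lemma~\ref{lem:linear} there is an integer
$a\ge0$ with
\[
\varphi(\grm)\subset\varpi^{-a}\grm,\qquad
\varpi^a\grh\subset\Omega\subset\varpi^{-a}\grh.
\]
The same $a$ works for every $y\in c^\tau$, because changing $y$
conjugates $\varphi$ by an element of $\Ad(K)$. For $i>3a$ let
$E_i\subset K(i-a)$ be the subgroup containing $K(i+a)$ that
corresponds to $\varpi^i\Omega/\varpi^{i+a}\grh$ under \eqref{eq:log}.

We first show that
\begin{equation}\label{eq:small}
K(i)\cdot y=E_i\,y.
\end{equation}
If $k\in K(i)$ and $k\equiv1+X\pmod{\varpi^{2i}\grm}$ with
$X\in\varpi^i\grh$, then
$\varphi(k)\equiv1+\varphi(X)\pmod{\varpi^{2i-a}\grm}$. So the images of
$k$ and $\varphi(k)$ in the abelian group $K(i-a)/K(2i-2a)$ are $X$ and
$\varphi(X)$. This gives $k\varphi(k)^{-1}\in E_i$. Conversely, the
image of any $e\in E_i$ in that group has the form $(1-\varphi)X$ with
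$X\in\varpi^i\grh$. For a corresponding $k\in K(i)$ we have
$k^{-1}\cdot(ey)=e'y$, where
\[
e'=k^{-1}e\varphi(k)\in K(2i-2a)\subset K(i+1+a)\subset E_{i+1}.
\]
Iterating and passing to the limit proves \eqref{eq:small}.

Fix $i>3a$. By \eqref{eq:log} and Lemmas~\ref{lem:lang} and
\ref{lem:linear}, we have
$\vol(E_i^\tau)=q^{s_-(x)}\vol(K(i)^\tau)$. The automorphism
$e\mapsto y^{-1}ey$ of $H(F_n)$ multiplies left Haar measure by
$q^{v(\det\Ad(y))}=q^{s_+(x)-s_-(x)}$. Hence $y^{-1}(K(i)\cdot y)^\tau$
is open of volume
\begin{equation}\label{eq:piece}
q^{s_+(x)}\vol(K(i)^\tau).
\end{equation}
Every $\tau$-stable $K(i)$-class in $c$ contains a point of $c^\tau$.
By left invariance, each of them therefore contributes
\eqref{eq:piece} to the volume of $y^{-1}c^\tau$.

It remains to count these classes. The set of $K(i)$-classes in $c$ is
$\tau$-equivariantly identified with $(K/K(i))/C$, where $C$ is the
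image of the stabilizer of $y$ in $K$. That stabilizer is contained in
$\grm^\varphi$, so $C$ is finite. By Lemma~\ref{lem:lang}(ii), exactly
$[K^\tau:K(i)^\tau]$ of the classes are $\tau$-stable. Multiplying this
number by \eqref{eq:piece} gives $q^{s_+(x)}$.
\end{proof}

\section{The orbit number formula}\label{sec:orbit}

We return to the groups $G$, $B=TU$ and $K$ of the introduction. All
parabolic subgroups $P=MN$ are standard and defined over $F$, and we
put $K_P=K\cap P(L)$, and similarly for $M$ and $N$. We use the
following facts from Bruhat--Tits theory; see \cite{HRap,HRos} and
\cite[Proposition~2.1.8]{CGP}.
\begin{enumerate}[(a)]
\item $K$ and $K_P=K_MK_N$ are the groups of $O_L$-points of smooth
affine $O_F$-models of $G$ and $P$ with connected fibers. The pair
$(M,K_M)$ satisfies the same hypotheses as $(G,K)$.
\item $G(L)=KP(L)$, and
$G(F_n)=\coprod_{\lambda\in\Lambda^\tau}t^\lambda U(F_n)K^\tau$.
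\item The map $K^\tau\backslash G(F_n)/K^\tau\to K\backslash G(L)/K$ is
injective.
\end{enumerate}
The models in (a) admit closed embeddings into some $\GL_d$, so
Proposition~\ref{prop:vol} applies to them. Each group of $F_n$-points
below carries the left Haar measure for which its intersection with $K$
has volume $1$.

Next we recall Kottwitz's classification \cite{K85,K97,K14}. Let
$\Gamma$ be the absolute Galois group of $F$, let
$\gra=(X_*(T)\otimes\R)^\Gamma$, and let $\Delta\supset\Delta_M$ be the
simple relative roots of $G$ and $M$. Put
\[
\gra_M^+=\{\nu\in\gra\mid\pair{\alpha,\nu}=0\text{ for }
\alpha\in\Delta_M,\ \pair{\alpha,\nu}>0\text{ for }
\alpha\in\Delta\smallsetminus\Delta_M\}.
\]
Write $\lambda^\diamond\in\gra$ for the Galois average of
$\lambda\in\Lambda$. The Kottwitz homomorphism
$\kappa_G:G(L)\to\pi_1(G)_\Gamma$ is constant on $\sigma$-conjugacy
classes, is trivial on $K$ and $U(L)$, and sends $t^\lambda$ to the
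image of $\lambda$. Moreover:
\begin{enumerate}[(a)]\setcounter{enumi}{3}
\item $\kappa_M$ maps the basic classes of $M(L)$ bijectively to
$\pi_1(M)_\Gamma$. The Newton point of the basic class with the same
image as $\lambda$ is the projection of $\lambda^\diamond$, along the
coroots of $M$, to the space annihilated by $\Delta_M$.
\item Every class $[b]$ of $G(L)$ comes from a unique pair
$(M,[b_M])$, where $[b_M]$ is a basic class of $M(L)$ with Newton point
in $\gra_M^+$. This point is $\nu_b$, and $[b]$ is basic if and only if
$M=G$.
\end{enumerate}

By Langlands' lemma \cite[IV.6.11]{BW}, for $\lambda\in\Lambda$ there is
a unique $M$ and a unique expression
\begin{equation}\label{eq:beta}
\lambda^\diamond=\nu-\sum_{\alpha\in\Delta_M}c_\alpha\alpha^\vee,
\qquad\nu\in\gra_M^+,\quad c_\alpha\ge0.
\end{equation}
Here $\nu$ is the dominant vector nearest to $\lambda^\diamond$ for any
Weyl-invariant inner product. We define
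$\beta(\lambda)=\beta_G(\lambda)$ to be the class of $G(L)$ containing
the basic class of $M(L)$ with the same image as $\lambda$ in
$\pi_1(M)_\Gamma$. Its Newton point is $\nu$, and
$\kappa_G(\beta(\lambda))=\kappa_G(t^\lambda)$. If $(M,[b_M])$ is the
pair attached to $[b]$, then
\begin{equation}\label{eq:levi}
\beta_G(\lambda)=[b]\quad\Longleftrightarrow\quad
\beta_M(\lambda)=[b_M].
\end{equation}
Indeed, both sides say that $\kappa_M(t^\lambda)=\kappa_M(b_M)$ and that
$\nu_b-\lambda^\diamond$ is a non-negative combination of the simple
coroots of $M$.

\begin{lem}\label{lem:par}
Let $(M,[b_M])$ be attached to $[b]$, let $P=MN$, and put
$[b]_P=[b_M]N(L)$.
\begin{enumerate}[(i)]
\item $[b]_P$ is a single $P(L)$-class.
\item Inclusion induces a $\tau$-equivariant bijection from the
$K_P$-classes in $[b]_P$ to the $K$-classes in $[b]$.
\item For $x\in[b]_P$ we have $s_+(x)=\pair{2\rho,\nu_b}$, both for
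$H=G$ and for $H=P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $m\in[b_M]$ and $\varphi=\Ad(m)\sigma$. The group $N$ has a
central filtration by $M$-stable $F$-subgroups whose graded pieces are
linear representations of $M$. On each piece $\varphi$ defines an
isocrystal, so $1-\varphi$ is surjective there. Going down the
filtration, we see that $u\mapsto u\varphi(u)^{-1}$ is surjective on
$N(L)$. Thus $N(L)\cdot m=N(L)m$.

(ii) The sets $[b]$ and $[b]_P$ are $\tau$-stable because
$\sigma(x)=x^{-1}\cdot x$. Surjectivity follows from $G(L)=KP(L)$. An
element of $G(L)$ that fixes $m\in[b_M]$ centralizes the Newton
homomorphism of $m$, hence lies in $M(L)$. By (i), any $g\in G(L)$
carrying one point of $[b]_P$ to another therefore lies in $P(L)$.
Applying this to $g\in K$ gives injectivity.

(iii) By (i) we may take $x\in[b_M]$. The slopes are then the numbers
$\pair{\alpha,\nu_b}$, where $\alpha$ runs through the weights of $T$ in
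the Lie algebra. The positive ones come from $\Lie N$, and their sum is
$\pair{2\rho,\nu_b}$.
\end{proof}

Let $f$ be a compactly supported $K^\tau$-bi-invariant function on
$G(F_n)$. Put
\[
I_G(f,b)=\int_{[b]\cap G(F_n)}f(g)\,dg,\qquad
f^P(m)=\int_{N(F_n)}f(mu)\,du.
\]
The set $[b]\cap G(F_n)$ is open by Proposition~\ref{prop:vol}. The
function $f^P$ on $M(F_n)$ is compactly supported and
$K_M^\tau$-bi-invariant, and $(f^P)^{B\cap M}=f^B$. By (c), $f$ has a
constant value $f(c)$ on $c^\tau$ for each $\tau$-stable $K$-class $c$.

\begin{prop}\label{prop:descent}
With the notation of Lemma~\ref{lem:par}, we have
\[
I_G(f,b)=q^{\pair{2\rho,\nu_b}}\sum_cf(c)=I_M(f^P,b_M),
\]
where $c$ runs through the $\tau$-stable $K$-classes in $[b]$.
\end{prop}

\begin{proof}
The set $[b]\cap G(F_n)$ is the disjoint union of the sets $c^\tau$.
Each has volume $q^{\pair{2\rho,\nu_b}}$ by Proposition~\ref{prop:vol}
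and Lemma~\ref{lem:par}(iii). This is the first equality. The same
argument for $P$, together with Lemma~\ref{lem:par}(ii), shows that the
middle term is the integral of $f$ over $[b]_P\cap P(F_n)$. In the
coordinates $(m,u)\mapsto mu$, left Haar measure on $P(F_n)$ is
$dm\,du$. So this integral equals $I_M(f^P,b_M)$.
\end{proof}

\begin{thm}\label{thm:volume}
For all $f$ and $b$ as above,
\[
I_G(f,b)=\sum_{\lambda\in\Lambda^\tau,\ \beta(\lambda)=[b]}f^B(t^\lambda).
\]
\end{thm}

\begin{proof}
We argue by induction on $|\Delta|$. If $[b]$ is not basic, then
$M\ne G$. The assertion follows from Proposition~\ref{prop:descent},
the induction hypothesis for $(M,f^P,b_M)$, and \eqref{eq:levi}.

Suppose that $[b]$ is basic, and put $\kappa=\kappa_G(b)$. Summing $f$
over the cosets $gK^\tau$ with $\kappa_G(g)=\kappa$ and using (b), we
obtain
\begin{equation}\label{eq:total}
\sum_{[b']:\ \kappa_G(b')=\kappa}I_G(f,b')
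=\sum_{\lambda\in\Lambda^\tau,\ \kappa_G(t^\lambda)=\kappa}f^B(t^\lambda).
\end{equation}
Both sums have finitely many nonzero terms, as $f$ has compact support.
Group the terms on the right according to $[b']=\beta(\lambda)$. By
(d), each $[b']\ne[b]$ that occurs is non-basic, so its contributions
to the two sides agree by the first paragraph. Hence so do those of
$[b]$. When $\Delta=\emptyset$ there is no such $[b']$, which starts
the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be the characteristic function of $Kt^\mu K\cap G(F_n)$. Then
$f^B(t^\lambda)=c_q(\mu,\lambda)$, and
$I_G(f,b)=q^{\pair{2\rho,\nu_b}}r_q(\mu,b)$ by
Proposition~\ref{prop:descent}. Now apply Theorem~\ref{thm:volume}.
\end{proof}

\section{Calculation of orbit numbers}\label{sec:calc}

Except in Example~\ref{ex:nonsplit}, we assume in this section that $G$
splits over $F_n$. Then $\Lambda^\tau=\Lambda=X_*(T)$. Let $W$ be the
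absolute Weyl group and $W_\mu(s)$ the Poincar\'e polynomial of the
stabilizer of $\mu$. The Hall--Littlewood polynomial is
\[
P_\mu(s)=\frac1{W_\mu(s)}\sum_{w\in W}
w\Bigl(e^\mu\prod_{\alpha>0}
\frac{1-se^{-\alpha^\vee}}{1-e^{-\alpha^\vee}}\Bigr)
=\sum_\lambda P_{\mu\lambda}(s)e^\lambda.
\]
We have $P_{\mu\lambda}(s)\in\Z[s]$ and
$P_{\mu\lambda}(0)=\dim V_\mu(\lambda)$. Macdonald's formula \cite{Mac}
states that
\begin{equation}\label{eq:mac}
c_q(\mu,\lambda)=q^{\pair{\rho,\mu+\lambda}}P_{\mu\lambda}(q^{-1}).
\end{equation}
By Kato's theorem \cite{Kato}, the character of $V_\mu$ is
$\sum_{\mu'\le\mu}m_\mu^{\mu'}(s)P_{\mu'}(s)$, where $\mu'$ is dominant
and $m_\mu^{\mu'}$ is Lusztig's analogue of weight multiplicity.

Consider the $\lambda$ with $\beta(\lambda)=[b]$. Their images in the
coinvariants $X_*(T)_\sigma$ differ by integral combinations of the
images of the simple coroots of $M$. By the description following
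\eqref{eq:levi}, there is a largest image $\lambda_b$, and the others
are obtained from it by subtracting non-negative integral combinations.
Put $V_\mu(\lambda_b)=\bigoplus_{\lambda\mapsto\lambda_b}V_\mu(\lambda)$.

\begin{cor}\label{cor:HL}
(1) We have
\[
r_q(\mu,b)=\sum_{\beta(\lambda)=[b]}
q^{\pair{\rho,\,\mu+\lambda-2\nu_b}}P_{\mu\lambda}(q^{-1}).
\]
This is a polynomial in $q$ with integer coefficients, and it satisfies
\eqref{eq:lead}. It depends only on the based root datum with its
$\sigma$-action and on $\mu$, $\nu_b$ and $\kappa_G(b)$.

(2) We have
\[
\sum_{\mu'\le\mu}q^{\pair{\rho,\mu-\mu'}}m_\mu^{\mu'}(q^{-1})\,r_q(\mu',b)
=\sum_{\beta(\lambda)=[b]}\dim V_\mu(\lambda)\,
q^{\pair{\rho,\,\mu+\lambda-2\nu_b}}.
\]

(3) If $\mu$ is minuscule, then
$r_q(\mu,b)=\sum q^{\pair{\rho,\,\mu+\lambda-2\nu_b}}$, summed over the
$\lambda\in W\mu$ with $\beta(\lambda)=[b]$.
\end{cor}

\begin{proof}
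The formula in (1) is Theorem~\ref{thm:main} combined with
\eqref{eq:mac}. Its right side lies in $\Z[q,q^{-1}]$ and remains
integer valued when $n$ is replaced by any multiple, so it lies in
$\Z[q]$. The exponent is largest exactly when
$\lambda\mapsto\lambda_b$, which gives \eqref{eq:lead}. Part (2)
follows from (1) and Kato's theorem. For (3), note that
$P_\mu(s)=\sum_{\lambda\in W\mu}e^\lambda$.
\end{proof}

The weights on the left in (2) are the Frobenius traces on the stalks
of the intersection complex of the Schubert variety of $\mu$. Thus the
weight spaces of $V_\mu$ are distributed among the classes $[b]$, and
each of them appears in exactly one weighted orbit count. The Chen--Zhu
formula concerns only the top weight $\lambda_b$ of each part.

For $\epsilon\in\{0,1\}^d$, let $\xi(\epsilon)$ be the lower convex hull
of the points $(i,\epsilon_1+\dots+\epsilon_i)$, $0\le i\le d$.

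\begin{cor}\label{cor:pdiv}
Let $\xi$ be a Newton polygon with slopes
$0\le\xi_1\le\dots\le\xi_d\le1$. The number of isomorphism classes of
$p$-divisible groups over $\Fpbar$ with Newton polygon $\xi$ and field
of moduli in $\F_q$ is
\[
q^{-\sum_{i<j}(\xi_j-\xi_i)}\sum_{\xi(\epsilon)=\xi}
q^{\#\{i<j\,\mid\,\epsilon_i<\epsilon_j\}}.
\]
\end{cor}

\begin{proof}
Take $F=\Q_p$, $G=\GL_d$ and $\mu=(1,\dots,1,0,\dots,0)$ with
$\sum\xi_i$ entries equal to $1$. The matrix of Frobenius on the
contravariant Dieudonn\'e module identifies the isomorphism classes
with the $K$-classes in $Kt^\mu K\cap[b]$, and $X\mapsto X^{(q)}$ with
$\tau$. Write $\lambda\in W\mu$ as $(\epsilon_d,\dots,\epsilon_1)$.
Then \eqref{eq:beta} says that the Newton polygon of $\beta(\lambda)$
lies on or below the path of $\epsilon$ and meets it at every vertex,
so it is $\xi(\epsilon)$. Finally,
$\pair{\rho,\mu+\lambda}=\#\{i<j\mid\epsilon_i<\epsilon_j\}$. Apply
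Corollary~\ref{cor:HL}(3).
\end{proof}

\begin{ex}\label{ex:nonsplit}
(1) Let $G$ be the unramified unitary group in three variables, $n$
even, and $\mu=(1,0,0)$. The elements $(1,0,0)$, $(0,1,0)$, $(0,0,1)$
have $c_q(\mu,\lambda)=q^2,q,1$, and $\beta$ maps the last two to the
basic class. Its orbit number is $q+1$.

(2) Let $G$ be the Weil restriction of $\GL_2$ from $\Q_p(\sqrt p)$ to
$\Q_p$. This ramified group governs abelian surfaces with real
multiplication by $\Q(\sqrt p)$. Here $\Lambda=\Z^2$. For $\mu=(2,0)$,
the elements $(2,0)$, $(1,1)$, $(0,2)$ have
$c_q(\mu,\lambda)=q^2,q-1,1$. So the orbit number is $1$ for the
ordinary class and $q$ for the supersingular class.
\end{ex}

\section{Supersingular abelian varieties and central leaves}
\label{sec:ss}

To recover a supersingular abelian variety from its Dieudonn\'e module
one must also remember the trace map. Likewise, a quasi-polarization
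has to be fixed exactly rather than up to a scalar. We first show that
this extra structure does not change the orbit number.

Suppose that $G$ is split, and let $\delta:G\to\mathbb G_m$ be a
character admitting a section $\chi:\mathbb G_m\to T$. A superscript
$1$ denotes the kernel of $\delta$ on a subgroup. As
$G\simeq G^1\times\mathbb G_m$ as schemes over $O_F$, the group scheme
$G^1$ is smooth with connected fibers, and so are $P^1$ and $M^1$. For
$z\in F^\times$ put $G^z=\delta^{-1}(z)=\chi(z)G^1$.

\begin{prop}\label{prop:fixed}
If $v(z)=\pair{\delta,\mu}$, then the number of $\tau$-stable
$K^1$-classes in $Kt^\mu K\cap[b]\cap G^z(L)$ equals $r_q(\mu,b)$.
\end{prop}

\begin{proof}
We may assume that $v(\delta(b))=v(z)$, since otherwise both numbers
vanish. This condition depends only on $\kappa_G(b)$. Give $G^z(F_n)$
the left translate of the measure on $G^1(F_n)$, and let $I^z_G(f,b)$
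be the integral of $f$ over $[b]\cap G^z(F_n)$. Passing from $G$ to
$G^1$, or from $P$ to $P^1$, only removes a slope $0$ from the Lie
algebra. Proposition~\ref{prop:vol} therefore gives
\[
I_G^z(f,b)=q^{\pair{2\rho,\nu_b}}\sum_cf(c),
\]
summed over the $\tau$-stable $K^1$-classes in $[b]\cap G^z(L)$. It is
thus enough to prove that $I^z_G(f,b)=I_G(f,b)$ for all $f$.

Since $K=K^1\chi(O_L^\times)$ and $\chi(O_L^\times)\subset K_P$, every
$K^1$-class in $[b]$ meets $[b]_P$. As in Lemma~\ref{lem:par}(ii), the
$K_P^1$-classes in $[b]_P\cap G^z(L)$ then correspond bijectively to
the $K^1$-classes in $[b]\cap G^z(L)$. Applying
Proposition~\ref{prop:vol} to $P^1=M^1N$, we obtain
$I_G^z(f,b)=I_M^z(f^P,b_M)$. By Proposition~\ref{prop:descent} and
induction on $|\Delta|$, the desired equality holds for non-basic $[b]$.

Each coset $gK^\tau$ with $v(\delta(g))=v(z)$ meets $G^z(F_n)$ in a
single coset of $(K^1)^\tau$, and both cosets have volume $1$. So
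$I_G^z(f,b')$ and $I_G(f,b')$ have the same sum over the classes with
$\kappa_G(b')=\kappa_G(b)$. The basic case follows by subtraction.
\end{proof}

For a $g$-dimensional abelian variety $A$ over $\Fpbar$, the
Dieudonn\'e module $\mathbb D=H^1_{\mathrm{cris}}(A)$ comes with an
isomorphism $\tr:\bigwedge^{2g}\mathbb D\to W(\Fpbar)$ that transforms
Frobenius into $p^g\sigma$. We call any such isomorphism a \emph{trace}.
The next result is due to Ogus \cite[Theorem~6.2]{Ogus}. We recall the
argument, which is valid for every $p$.

\begin{lem}\label{lem:ogus}
For $g\ge2$, the map $A\mapsto(\mathbb D,\tr)$ is a bijection between
the isomorphism classes of $g$-dimensional supersingular abelian
varieties over $\Fpbar$ and those of supersingular Dieudonn\'e modules
of rank $2g$ with a trace.
\end{lem}

\begin{proof}
Every such module belongs to a variety isogenous to the $g$-th power of
a supersingular elliptic curve. Two traces on it differ by an element
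of $\Z_p^\times$, and only the class of this element modulo the open
subgroup $(\Z_p^\times)^{2g}$ matters. An isogeny of degree $u$ prime
to $p$ preserves the module and changes the trace by $u$. These degrees
are dense in $\Z_p^\times$, so the map is surjective.

Let $\psi$ be an isomorphism between the pairs attached to $A$ and
$A'$. The self-quasi-isogenies of $A$ form the group
$\GL_g(D_{p,\infty})$. On it the degree is the reduced norm, with image
$\Q_{>0}$. Hence there is a quasi-isogeny $\phi:A\to A'$ of degree $1$.
For each prime $\ell$ we can now choose
$\gamma_\ell\in\SL_g(D_{p,\infty}\otimes\Q_\ell)$, almost all equal to
$1$, such that $\phi\gamma_\ell$ is an isomorphism of $\ell$-divisible
groups. For $\ell\ne p$ this is possible because the two Tate lattices
have the same covolume, and for $\ell=p$ we use $\psi$. Since $g\ge2$,
strong approximation gives $\gamma\in\SL_g(D_{p,\infty})$ with the same
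property at all $\ell$. Then $\phi\gamma$ is an isomorphism.
\end{proof}

By a \emph{principal quasi-polarization} of a Dieudonn\'e module with
Frobenius $\mathsf F$ we mean a perfect alternating form satisfying
$\pair{\mathsf Fx,\mathsf Fy}=p\,\sigma\pair{x,y}$.

\begin{cor}\label{cor:leaves}
Let $\xi$ be a symmetric Newton polygon with slopes
$0\le\xi_1\le\dots\le\xi_{2g}\le1$. The number of isomorphism classes
of principally quasi-polarized Dieudonn\'e modules over $\Fpbar$ with
Newton polygon $\xi$ and field of moduli in $\F_q$ is
\[
\sum_\epsilon q^{\sum_{i=1}^g(g+1-i)(2\xi_i-\epsilon_i)},
\]
where $\epsilon\in\{0,1\}^{2g}$ satisfies
$\epsilon_i+\epsilon_{2g+1-i}=1$ for all $i$, and $\xi(\epsilon)=\xi$.
\end{cor}

\begin{proof}
Take $F=\Q_p$ and $G=\GSp_{2g}$, with $\mu=(1^g,0^g)$, with $\delta$
the multiplier, and with $z=p$. A choice of symplectic basis identifies
the classes to be counted with those in Proposition~\ref{prop:fixed}.
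The elements of $W\mu$ are the
$\lambda=(\epsilon_{2g},\dots,\epsilon_1)$ with
$\epsilon_i+\epsilon_{2g+1-i}=1$. The isometry
$(x_i)\mapsto(1-x_{2g+1-i})$ fixes $\lambda$ and preserves the dominant
chamber of $\GL_{2g}$, so it fixes the nearest dominant vector. Thus
$\beta(\lambda)$ has Newton polygon $\xi(\epsilon)$, as for $\GL_{2g}$.
Finally,
\[
\pair{\rho,\mu+\lambda}=\sum_{i=1}^g(g+1-i)(1-\epsilon_i),\qquad
\pair{2\rho,\nu_b}=\sum_{i=1}^g(g+1-i)(1-2\xi_i),
\]
and Corollary~\ref{cor:HL}(3) gives the result.
\end{proof}

Geometrically, Corollary~\ref{cor:leaves} counts the central leaves
defined over $\F_q$ in the Newton stratum $\xi$ of the Siegel moduli
space.

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
The polygon $\xi(\epsilon)$ is supersingular exactly when $\epsilon$
has $g$ ones and $g$ zeros and no initial segment of $\epsilon$ has
more zeros than ones.

(1) Take $F=\Q_p$, $G=\GL_{2g}$, $\mu=(1^g,0^g)$, $\delta=\det$ and
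$z=p^g$. In a basis with $\tr(e_1\wedge\dots\wedge e_{2g})=1$, the
matrix of Frobenius lies in $G^z(L)$ and is well defined up to the
action of $K^1$. The trace commutes with base change, so
$A\mapsto A^{(q)}$ corresponds to $\tau$. By Lemma~\ref{lem:ogus} and
Proposition~\ref{prop:fixed}, the required number is the one given by
Corollary~\ref{cor:pdiv} for the supersingular polygon. Let $a_i$ be
the number of zeros before the $i$-th one in $\epsilon$. The condition
on $\epsilon$ becomes $0\le a_1\le\dots\le a_g$ with $a_i<i$, and the
exponent is $\sum a_i$.

(2) In Corollary~\ref{cor:leaves}, $\epsilon$ is determined by the
positions $i_1<\dots<i_m$ of the zeros among its first $g$ entries. The
condition on $\epsilon$ becomes $i_j\ge2j$ for all $j$. With
$k_j=g+1-i_j$, the exponent is $\sum k_j$.
\end{proof}

\begin{rem}
The hypothesis $g\ge2$ in Theorem~\ref{thm:ss}(1) is the Eichler
condition for $\Mat_g(D_{p,\infty})$. For $g=1$ there is a single
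Dieudonn\'e module with trace, and the numbers $h$ and $2t-h$ arise
entirely from the failure of strong approximation. Note also that we
count classes over $\Fpbar$ that are fixed by Frobenius. We do not
count their $\F_q$-forms or their endomorphism rings, which are the
objects studied for superspecial surfaces in \cite{XY}.
\end{rem}

\end{document}
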